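\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\ev}[1]{\mathsf{#1}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\mi}{\mu_{\mathrm{in}}}
\newcommand{\mo}{\mu_{\mathrm{out}}}

\title{Rotated vector fields at the 1:4 resonance: global phase diagram and Arnold's versality conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the family $\dot z=\varepsilon z+Az|z|^2+\bar z^3$, which models the loss of stability of a periodic orbit at the 1:4 resonance. Arnold conjectured that finitely many curves cut the $A$-plane into finitely many regions, in each of which this family is a versal unfolding of fixed type. Our main result proves the conjecture for fibrewise topological equivalence and gives the sequence of bifurcations in every region. In particular, there is no boundary curve besides those known explicitly and the three found numerically by Berezovskaya and Khibnik.

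\vspace{0.3cm}
\noindent{\bf Keywords:} equivariant vector fields $\cdot$ Li\'enard systems $\cdot$ rotated vector fields $\cdot$ separatrix connections $\cdot$ strong resonance $\cdot$ versal unfoldings
\end{abstract}

\section{Introduction}

A self-sustained oscillation loses stability when a pair of its multipliers leaves the unit circle. If this happens near a primitive $q$-th root of unity, the dynamics is approximated by a planar vector field with a rotational symmetry of order $q$ \cite{Arn77}. For $q\neq4$ the generic two-parameter unfoldings of these fields have been classified; see \cite{CLW94,Kuz98}. For $q=4$ Arnold proposed the model
\begin{equation}\label{model}
\dot z=\varepsilon z+Az|z|^2+\bar z^3,\qquad z\in\mathbb C,
\end{equation}
where $\varepsilon\in\mathbb C$ is the unfolding parameter and $A\in\mathbb C$ is a constant. He conjectured that finitely many curves divide the $A$-plane into finitely many regions, that \eqref{model} is \emph{versal} for $A$ in any of them, and that its type depends only on the region \cite{Arn77}, \cite[\S35]{Arn88}.

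Several kinds of evidence are available. The \emph{local} bifurcations are understood \cite{Arn77,Wan78}, the \emph{near-Hamiltonian} case was studied in \cite{Nei78}, and limit cycles have been controlled in parts of the phase space or of the parameter space \cite{AGP08,ChSu92,Zeg93}. Three \emph{nonlocal} boundary curves were computed by Berezovskaya and Khibnik \cite{BeKh80}. Krauskopf listed the resulting bifurcation sequences and built a model of the bifurcation set, which is complete under assumptions supported by numerics \cite{Kra94a,Kra94b,Kra97}. Counting cycles is not enough to prove the conjecture. One must also show that the separatrix connections split with nonzero speed, that different bifurcations do not coincide, and that the boundary curves have no undetected components.

In the present paper we prove all these facts. The guiding idea is taken from Collet and Formentin \cite{CoFo18}. In a dissipative Curie--Weiss model they pass to Li\'enard form and use \emph{rotated vector fields} \cite{Duf53,Per01} to turn a local bifurcation picture into a global phase diagram. The parameter $\arg\varepsilon$ does not rotate \eqref{model}. It does, however, act as a rotation parameter on every closed invariant curve around the origin. For the remaining homoclinic loops we recover monotonicity from a weighted inequality. A second rotation, along the circles $|A|=\mathrm{const}$, then controls the boundary curves. To treat multiple cycles we adapt arguments of Yu, Chen, Huang and Liu \cite{YCL23,YHL23} and of Zhang \cite{Zha86}.

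Section~\ref{sect:results} describes the model and states the results. The proofs are in Section~\ref{sect:proofs}, with two technical points left to the appendices.

\section{Description of the model and results}\label{sect:results}

Write $\varepsilon=\mu+i\omega$ and $A=a+ib$. Up to scaling, the phase portrait for $\varepsilon\ne0$ depends only on $A$ and $\alpha=\arg\varepsilon$. Complex conjugation replaces $(\varepsilon,A)$ by $(\bar\varepsilon,\bar A)$. Time reversal combined with a rotation by $\pi/4$ replaces it by $(-\varepsilon,-A)$. So it suffices to describe the quadrant $a,b\le0$. Objects that differ by a rotation through $\pi/2$ are counted as one.

We use the following symbols for bifurcations.
\begin{itemize}
\item $\ev H_0$ and $\ev H$: a Hopf point with nonzero first Lyapunov number, at the origin and away from it respectively.
\item $\ev S$ and $\ev S^\circ$: a quadratic saddle-node with nonzero trace. In $\ev S$ the centre separatrix does not join two saddle-nodes. In $\ev S^\circ$ it enters the next one through the interior of its nodal sector.
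\item $\ev{Sq}$ and $\ev{Cl}$ (\emph{square} and \emph{clover}): a chain of saddle connections around the origin, along which $\arg z$ turns in the sense of $\omega$ and in the opposite sense respectively. The saddle has nonzero trace.
\item $\ev L$: a saddle loop with nonzero trace that does not surround the origin.
\item $\ev F$: a cycle of multiplicity two.
\end{itemize}

Let $\Omega=\{a<0,\ |A|>1\}$, and write its points as $A=-Re^{i\gamma}$ with $|\gamma|<\pi/2$. As $\alpha$ decreases from $\pi$ to $0$, nonzero equilibria appear at a first saddle-node if $b<1$, and disappear at a second one if $b<-1$. Let $\cQ$ (respectively $\cC$) be the set of $A\in\Omega$ for which the centre separatrix of the first (second) saddle-node is also a strong separatrix. Let $\cT$ be the set of $A\in\Omega$ for which a clover-shaped connection with zero trace occurs for some $\alpha\in(0,\pi)$. Finally, let
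\[
\cB=\Big\{-1<a<0,\ \ b=-\tfrac{1+a^2}{\sqrt{1-a^2}}\Big\}
\]
be the Bogdanov--Takens curve. We denote by $\Sigma$ the union of $\{a=0\}$, $\{|a|=1\}$, $\{|A|=1\}$, the sets $\cB,\cQ,\cC,\cT$, and their images under reflections in the axes.

\begin{theorem}[Phase diagram]\label{thm:PD}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The sets $\cQ$ and $\cC$ are the graphs of analytic functions $\gamma_Q(R)$ and $\gamma_C(R)$ on $(1,\infty)$, with $\gamma_Q$ increasing and $-\gamma_Q<\gamma_C$. The set $\cT$ is a single bounded analytic arc, properly embedded in $\Omega$ and contained in $\{a\ge-1,\ b<-1\}$. The set $\Sigma$ is closed, and its complement has finitely many components.
\item Let $A\notin\Sigma$, $a<0$ and $b\le0$. As $\alpha$ decreases from $\pi$ to $-\pi$, the bifurcations listed below occur one at a time, each unfolded transversally by $\alpha$. For all other $\alpha$, the equilibria and cycles are hyperbolic and there is no saddle connection.

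If $|A|<1$, the sequence is $\ev H_0\ \ev{Sq}\ \ev{Sq}\ \ev H_0$. If $|A|>1$, it is a head followed by a tail:
\[
\begin{array}{ll@{\qquad\quad}ll}
\text{head}&&\text{tail}&\\ \hline
\ev S\ \ev H_0\ \ev{Sq}&\text{if } a>-1, & \ev{Sq}\ \ev S\ \ev H_0&\text{if }\gamma<-\gamma_Q,\\
\ev H_0\ \ev S\ \ev{Sq}&\text{if } a<-1,\ \gamma>\gamma_Q, & \ev S^\circ\ \ev H_0&\text{if }-\gamma_Q<\gamma<\gamma_C,\\
\ev H_0\ \ev S^\circ&\text{if }\gamma<\gamma_Q, & [\ev F]\ \ev{Cl}\ [\ev L\ \ev H]\ \ev S\ \ev H_0&\text{if }\gamma>\gamma_C.
\end{array}
\]
The block $[\ev F]$ is present exactly when $A$ lies in the bounded component of $\Omega\setminus\cT$. The block $[\ev L\ \ev H]$ is present exactly when $A$ lies below $\cB$.
\end{enumerate}
\end{theorem}

Next we consider an arbitrary smooth family of planar vector fields that commute with $z\mapsto iz$. We assume that at $\eta=0$ the linear part vanishes and the coefficient of $\bar z^3$ does not. After a linear change of $z$, the family reads
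\begin{equation}\label{general}
\dot z=\varepsilon(\eta)z+A(\eta)z|z|^2+\bar z^3+O(|z|^5),\qquad \eta\in\mathbb R^n,\quad\varepsilon(0)=0 .
\end{equation}

\begin{theorem}[Versality]\label{thm:vers}
Suppose $A(0)\notin\Sigma$. There are a closed topological disc $D$ around $z=0$ and a continuous function $e(\eta)$, with $|e|=|\varepsilon|$, such that the following holds. For every small $\eta$, an equivariant homeomorphism of $D$ maps the oriented orbits of \eqref{general} onto those of \eqref{model} with parameters $(e(\eta),A(0))$.

If $n=2$ and $\varepsilon$ is a local diffeomorphism, then $e$ can be taken to be a local homeomorphism. Moreover, two values of $A$ in the same component of $\mathbb C\setminus\Sigma$ give equivalent families \eqref{model}.
\end{theorem}

Theorems~\ref{thm:PD}(a) and~\ref{thm:vers} together give the conjecture recalled in the introduction. The equivalence is the fibrewise one used in \cite{Kuz98}: we do not claim that the homeomorphism of $D$ depends continuously on $\eta$.

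\begin{remark*}
The numerical picture of the $A$-plane has twelve regions in each quadrant. Theorem~\ref{thm:PD} shows that no curve is missing from it, but does not certify this number. For that one would need that $\cQ\cap\cC$ is empty and that $\cC\cap\{a=-1\}$ and $\cT\cap\cB$ are single points. We prove only that these three sets are finite. Accordingly, statement (b) allows one sequence that has not been observed, namely $\ev H_0\,\ev S^\circ\,\ev{Cl}\ \ev S\,\ev H_0$. It can occur only if $\cQ$ crosses $\cC$.
\end{remark*}

\section{Proofs}\label{sect:proofs}

Throughout, $a<0$ and $|A|\ne1$.

\subsection{Proof of Theorem~\ref{thm:PD}}

\paragraph{Containment.} Let $X_0=Az|z|^2+\bar z^3$.

\begin{lemma}\label{lem:V}
There is a homogeneous polynomial $V$, invariant under $z\mapsto iz$ and positive for $z\neq0$, whose critical points along the nonconstant orbits of $X_0$ are nondegenerate minima. They fill finitely many rays. If $|A|>1$, there are none and $V$ decreases.

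The same holds for a field $X$ on any annulus where $|z|^{-3}|X-X_0|+|z|^{-2}|DX-DX_0|$ is small enough, with the rays replaced by curves transverse to the levels of $V$.
\end{lemma}

\begin{proof}
If $|A|>1$, take $V=|z|^4-\operatorname{Re}(z^4/A)$. Then $\dot V=4a(1-|A|^{-2})|z|^6<0$.

If $|A|<1$, put $\xi=z^4=x+iy$, so that $\dot\xi=4|\xi|^{3/2}(1+A\xi/|\xi|)$. Then $\dot x>0$, and the slope $p=dy/dx$ is smooth and homogeneous of degree $0$. For $V=k^2x^2+y^2$ we have $\frac12d^2V/dx^2=k^2+p^2+y\,dp/dx$ along orbits. The last term is bounded, so the sum is positive for large $k$. In particular, the homogeneous function $\dot V$ has nonzero angular derivative at its zeros.

All these conditions are open and invariant under scaling.
\end{proof}

By looking at the maximum of $V$, we see that every compact invariant set of \eqref{model} lies in a disc $|z|^2\le K|\varepsilon|$, with $K$ locally uniform in $A$. If $|A|>1$, all forward orbits are bounded.

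\paragraph{Reduction to a cylinder.} Put $s=|z|^{-2}$, $\ell=\log s$, $\psi=4\arg z$ and $d\tau=2|z|^2dt$. On the quotient of the punctured plane by the symmetry, \eqref{model} becomes
\begin{equation}\label{cyl}
s'=-su,\qquad\psi'=2v,\qquad u+iv=\varepsilon s+A+e^{-i\psi}.
\end{equation}
A \emph{loop} is a homoclinic orbit of \eqref{cyl} together with its equilibrium. A \emph{circuit} is a cycle or a loop. We draw $\psi$ horizontally and call the lines $\psi=\mathrm{const}$ meridians.

The divergence of \eqref{model} is $2\mu+4a|z|^2$, so there are no circuits for $\mu\le0$.

If $\omega=0<\mu$, the equation for $\psi$ decouples and $1/s$ solves a linear equation. For $|b|>1$ there are no equilibria, and there is one cycle, which is hyperbolic. For $|b|<1$ the equilibria are hyperbolic and the stable manifold of the saddle is a meridian, so there are no circuits. For $|b|=1$ there is a saddle-node whose strong stable manifold is a meridian. Its centre separatrix returns to it from outside that meridian, so this is $\ev S^\circ$.

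By conjugation it remains to treat $\omega>0$, for all real $b$. Unless stated otherwise, we rescale $s$ so that $\omega=1$. The parameter is then $\mu=\cot\alpha$. Set
\[
m=\sin\psi-b,\qquad N=\mu m+a+\cos\psi,\qquad C=\cos\psi-a .
\]
Then $v=s-m$ and $u=N+\mu v$. On the nullcline $v=0$ we have $v'=-sN$. The divergence in the coordinates $(\psi,\ell)$ is $-u-C$, so the multiplier of a cycle is $\exp(-\oint C\,d\tau)$. Along an orbit define
\[
Z=\exp\int C\,d\tau,\qquad \zeta=\frac{Zv}{s},\qquad E=\frac1s-\frac m{2s^2}.
\]
Direct differentiation gives
\begin{equation}\label{id}
Z'=CZ,\qquad \zeta'=-NZ,\qquad E'=\frac{v(\mu s+a)}{s^2}.
\end{equation}

We also need the Melnikov formula. Consider a saddle loop, or a loop from the centre separatrix to a strong stable separatrix of a saddle-node. Vary $(u,v)$ by $(\delta u,\delta v)$; in the second case, do so among fields with a saddle-node at the same point. The splitting of the separatrices is analytic in the parameters, and its derivative is a positive multiple of
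\begin{equation}\label{mel}
M=\int_{-\infty}^{\infty}\frac Zs\,(v\,\delta u-u\,\delta v)\,d\tau .
\end{equation}
The splitting is counted positive when the outgoing separatrix passes on the right-hand side of the incoming one. The formula holds for any $\omega$. It is classical for saddles \cite{ALGM73}; for saddle-nodes see Appendix~\ref{app:sn}.

\paragraph{Local analysis.} The origin has a transversal Hopf bifurcation at $\mu=0$, with Lyapunov number proportional to $a$.

The equilibria of \eqref{cyl} are the zeros of $N$ with $s=m>0$. They correspond to the points $(\cos\psi,\sin\psi)$ where the ray $s\mapsto(-a-\mu s,\,b+s)$ meets the unit circle. The determinant there is $2s\,\partial_\psi N$ and the trace is $-C=\mu s+2a$.

If $|A|<1$, there is exactly one equilibrium, a saddle. Let $|A|>1$. For $b\ge1$ there is no equilibrium. For $b<1$ there are two exactly when $\mu$ is in an interval $(\mu_1,\mu_2)$. Here $\mu_2>0$, and $\mu_2$ is finite if and only if $b<-1$. The equilibrium with larger $s$ is a saddle, at $\psi=\psi_s$. The other is an antisaddle, at $\psi_f\in(\psi_s,\psi_s+2\pi)$. We have $N<0$ on $(\psi_s,\psi_f)$ and $N>0$ on $(\psi_f,\psi_s+2\pi)$.

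At $\mu_1$ and $\mu_2$ the ray is tangent to the circle. The tangency is quadratic, and turning the ray unfolds it transversally (also when $\omega=0$). At $\mu_1$ we have $N\le0$ and $\cos\psi>0$ at the equilibrium, so the trace is negative. Moreover $\mu_1<0$ exactly when $a>-1$, $b<0$, and $\mu_1=0$ exactly when $a=-1$, $b<0$. At $\mu_2$ we have $N\ge0$.

For $\mu>0$ put
\[
s_0=|a|/\mu,\qquad P=(a,\ b+2s_0).
\]
The point $P$ lies on the ray. It is the common zero of $N$ and $C$, viewed as affine functions of $(\cos\psi,\sin\psi)$. An equilibrium has zero trace exactly when it corresponds to $P$. When $P$ is in the open unit disc, the antisaddle is a sink and the saddle has positive trace.

As $\mu$ grows, $P$ moves down a vertical line. From the sign of the determinant, $P=(a,\sqrt{1-a^2})$ is always a saddle. The point $P=(a,-\sqrt{1-a^2})$ is an antisaddle if $A$ is below $\cB$, a cusp (at $\mu=\mu_2$) if $A\in\cB$, and a saddle otherwise. So there is one Hopf value $\mu_H$ if $A$ is below $\cB$, and none otherwise. It is transversal, because $\partial_\mu\psi_f\ne0$ and $\sin\psi_f\neq0$.

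\paragraph{Lyapunov number.} Let $y=\ell+\mu\psi/2$, so that $y'=-N$. After a change of time, \eqref{cyl} becomes the generalized Li\'enard system
\[
\dot\psi=e^y-F(\psi),\qquad\dot y=-g(\psi),\qquad F=me^{\mu\psi/2},\quad g=\tfrac12Ne^{\mu\psi/2},
\]
with $\partial_\psi F/g=1+C/N$. At $\mu_H$ the functions $C$ and $N$ share the zero $\psi_f$, and their other zeros differ. Hence $C/N$ is regular at $\psi_f$, with nonzero derivative. Replacing $C/N$ by its value at $\psi_f$ would make $F$ a function of $\int g$, which gives a centre by symmetry. This replacement changes $F$ first in its cubic term. So the first Lyapunov number is nonzero; compare \cite{Wan78}.

\paragraph{Global analysis.} In the next five lemmas $\mu>0$.

\begin{lemma}\label{lem:types}
Every circuit is of one of three types:
\begin{itemize}
\item \emph{inner}: a graph over the $\psi$-circle, with $v>0$ at regular points;
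\item \emph{outer}: a graph over the $\psi$-circle, with $v<0$ at regular points;
\item \emph{small}: two graphs over an interval $[\psi_-,\psi_+]\subset[\psi_s,\psi_s+2\pi]$, enclosing the antisaddle.
\end{itemize}
Along a convergent sequence of admissible parameters, a Hausdorff limit of inner (outer) circuits is an inner (outer) circuit.
\end{lemma}

\begin{proof}
Successive crossings of a generic meridian by a Jordan curve have opposite directions. So a circuit crosses such a meridian at most once in $v>0$ and at most once in $v<0$. If $v\neq0$ at all regular points, the circuit is inner or outer.

At a regular point with $v=0$ we have $v'\ne0$, so nearby meridians are crossed in both directions. The circuit is then contractible and consists of two graphs. No equilibrium has an elliptic sector, so the circuit encloses an equilibrium, which must be the antisaddle. We have $N<0$ at a left turning point and $N>0$ at a right one, and the range of $\psi$ has length at most $2\pi$. Hence $\psi_s$ is not interior to this range.

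A limit of inner circuits is compact, by Lemma~\ref{lem:V} and because $\mu s\le1+|a|$ on every circuit. It is connected and invariant, lies in $v\ge0$, and meets every meridian. It does not contain the antisaddle, near which orbits are trapped or cross $v=0$. At its regular points $v>0$, and near the meridian of such a point the approximating graphs converge to a single orbit. So the limit is an inner circuit. The outer case is the same.
\end{proof}

Inner and outer saddle loops are the square and clover connections. For an inner or outer cycle, let $\Pi$ be the return map on a meridian, in the coordinate $\ell$. The second assertion of (ii) below is a geometric variant of the multiplicity criterion in \cite{YCL23,YHL23}.

\begin{lemma}\label{lem:est}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If there is an inner circuit, then $s_0\ge1-b$, the point $P$ is outside the closed unit disc, and all equilibria have negative trace. Inner cycles have $\Pi'<1$.
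\item If there is an outer circuit, then $b<-1$ and $s_0<\sqrt{b^2-1}$. An outer cycle with $\Pi'=1$ has $\Pi''>0$.
\item A loop at $\mu_1$ is inner. A loop at $\mu_2$ is outer, and its equilibrium has negative trace.
\end{enumerate}
\end{lemma}

\begin{proof}
On an inner or outer circuit $s$ is not constant, and $\oint dE=0$ gives
\begin{equation}\label{balance}
\int_0^{2\pi}\frac{s-s_0}{s^2}\,d\psi=0 .
\end{equation}
Note also that $s'=-s\cos\psi$ on the level $s=s_0$.

(i) At the minimum of $s$ we have $s<s_0$ and $u=0$, hence $\cos\psi>0$. From there the circuit cannot rise above $s_0$ before $\psi=\pi/2$. Thus $s_0\ge s(\pi/2)\ge m(\pi/2)=1-b$. It follows that $b+2s_0>1$ and that $C-N=\mu(2s_0-m)>0$ everywhere. In particular the traces are negative. By \eqref{id}, the positive function $Z+\zeta=Z(1+v/s)$ increases. So $Z$ grows over the period of a cycle, which means $\Pi'<1$.

(ii) Here $0<s\le m$ for all $\psi$, so $b<-1$. By \eqref{balance} and the Cauchy--Schwarz inequality,
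\[
s_0\le\frac{2\pi}{\int s^{-1}d\psi}<\frac{2\pi}{\int m^{-1}d\psi}=\sqrt{b^2-1}.
\]
If $\Pi'=1$, then $(\zeta,Z)$ traces a closed curve in the half-plane $\zeta<0$, with velocity $Z(-N,C)$. The velocity has zero mean, so the ellipse $\psi\mapsto(-N,C)$ surrounds the origin. This ellipse is the image of the unit circle under an affine map of determinant $\mu>0$, and $\psi$ decreases by $2\pi$. The velocity therefore makes one monotone clockwise turn. Hence the curve is the clockwise boundary of a convex set $K$.

Write $d\ell/d\psi=G=-\mu/2-N/(2v)$. Then
\[
G_\ell=\frac{Ns}{2v^2}=-\frac{d}{d\psi}\log|\zeta|,\qquad G_{\ell\ell}=\Big(1-\frac{2Z}\zeta\Big)G_\ell .
\]
The first variation is $\zeta_0/\zeta$, where $\zeta_0<0$ is the initial value. The second variation gives
\[
\Pi''=\oint\Big(1-\frac{2Z}{\zeta}\Big)\,d\Big(\frac{\zeta_0}{\zeta}\Big)=2\zeta_0\oint\frac{Z\,d\zeta}{\zeta^3}=2\zeta_0\iint_K\frac{d\zeta\,dZ}{\zeta^3}>0 .
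\]

(iii) Now $N$ does not change sign, so $\zeta$ is strictly monotone. If the trace is negative, then $\zeta\to0$ as $\tau\to-\infty$, and $v$ has the sign of $-N$. This gives the stated types. If the trace at $\mu_2$ were positive, then $\zeta\to0$ as $\tau\to+\infty$. The loop would be inner, against (i). At a cusp $\psi_e$ we have $|v|\asymp|\psi-\psi_e|^{3/2}$ on the separatrices and $C=O(\psi-\psi_e)$. Then $Z$ is bounded and $\zeta\to0$ at both ends, which is impossible.
\end{proof}

We can now use $\mu$ as a rotation parameter in each of the regions $v>0$ and $v<0$.

\begin{lemma}\label{lem:fam}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $b<1$, an inner loop exists for ex\-act\-ly one value $\mi$. There is one inner cycle for $0<\mu<\mi$, and none otherwise. If $b\ge1$, there is one inner cycle for every $\mu>0$.
\item If $b<-1$, an outer loop exists for exactly one value $\mo$, which is continuous in $A$. If its trace is negative, all outer cycles are hyperbolic. If its trace is positive, exactly one outer cycle is not hyperbolic. This is a transversally unfolded double cycle, at a value $\mu_F<\mo$.
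\item Outer circuits occur only for $\mu>\mi$. Inner and outer saddle loops are unfolded transversally by $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Increasing $\mu$ lowers $s'$ and does not change $\psi'$. So an inner or outer circuit for one value of $\mu$ is crossed in only one direction by the field for any other value. Consequently circuits of the same type for different values are disjoint. Two disjoint graphs on the same side of the nullcline cannot both touch it. Hence each type of loop occurs for at most one $\mu$. We also have $\partial_\mu\Pi<0$.

Fix a meridian, and let $J$ be the set of its points $s$ that lie on an outer cycle for some value $\mu(s)$. By the implicit function theorem, $J$ is open, $\mu(s)$ is analytic, and $\mu'(s)$ has the sign of $\Pi'-1$. The set $J$ is not empty. Indeed, for large $\mu$ a circle $s=\mathrm{const}<\min m$ is crossed downwards, and the Poincar\'e--Bendixson theorem applies below it.

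The cycles are nested, and $\mu(s)$ is bounded away from $0$ by Lemma~\ref{lem:est}(ii). At an endpoint of a component of $J$ there are two possibilities. Either $\mu\to\infty$, which forces $s\to0$, or the cycles converge to a loop, by Lemma~\ref{lem:types}. A loop can be approached only from below. Hence $J=(0,\bar s)$, with $\mu\to\infty$ at $0$ and a loop at $\bar s$. Continuity of $\mo$ follows from uniqueness and Lemma~\ref{lem:types}.

By Lemma~\ref{lem:est}(ii), every critical point of $\mu(s)$ is a nondegenerate minimum. Near $\bar s$ the cycles spend most of their period near the equilibrium, so $\Pi'-1$ has the sign of its trace. This proves (ii).

For inner cycles the argument is the same, with $\mu'(s)<0$ throughout. They exist for small $\mu$, by the Hopf bifurcation, and can approach a loop only from above. If $\mu\to0$ they shrink to $z=0$, because they meet the level $s_0$ and the origin attracts at $\mu=0$. If $b<1$, then $\mu$ is bounded by Lemma~\ref{lem:est}(i), so the family ends in a loop. If $b\ge1$, there is no equilibrium and $\mu\to\infty$.

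The first claim of (iii) follows from $\sqrt{b^2-1}<1-b$. For the second, $\delta u=s$ and $\delta v=0$ in \eqref{mel} give $M=\int Zv\,d\tau\ne0$.
\end{proof}

On small circuits $v$ changes sign, so this argument does not apply to them. We first treat cycles, by Zhang's comparison method \cite{Zha86}. Their uniqueness goes back to Zegeling \cite{Zeg93}.

\begin{lemma}\label{lem:small}
If there is a small circuit, then $P$ is in the open unit disc. There is at most one small cycle, and it is hyperbolic and repelling.
\end{lemma}

\begin{proof}
Suppose $P$ is not in the open disc. Some line through $P$ misses that disc, and $N$ changes sign on the circle. So $C-\kappa N$ has constant sign for some $\kappa$. By \eqref{id}, $Z(1+\kappa v/s)$ is strictly monotone along orbits. On a circuit $1+\kappa v/s$ is periodic or tends to $1$ at both ends, so it has no zero. It has none inside either, since $v/s$ is monotone on meridians. The field divided by $s(1+\kappa v/s)$ has divergence
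\[
-\frac{C-\kappa N}{s(1+\kappa v/s)^2},
\]
which contradicts Green's theorem.

So $P$ is in the open disc, and the vector $(-N,C)$ turns counterclockwise as $\psi$ increases. Thus $C/N$ decreases from $+\infty$ to $-\infty$ on each of the intervals $(\psi_s,\psi_f)$ and $(\psi_f,\psi_s+2\pi)$.

Let $\Gamma$ be the innermost small cycle, with range $[\psi_-,\psi_+]$. Put $\kappa=(C/N)(\psi_-)$ and $f=C-\kappa N$. Then $f>0$ on an interval $(\psi_-,\psi_0)$ with $\psi_0>\psi_f$, and $f<0$ on either side of it. For an orbit making one turn from the section $\{\psi=\psi_0,\ v>0\}$, put $I=-\int f\,d\tau$. Since $y'=-N$, on a cycle $-\oint f\,d\tau$ is the logarithm of the multiplier. The antisaddle is a sink, so this is nonnegative on $\Gamma$. In particular $\psi_0<\psi_+$.

Compare $I$ on $\Gamma$ and on a turn outside $\Gamma$.
\begin{itemize}
\item Over $[\psi_-,\psi_0]$ each of the two arcs contributes $-\int f\,d\psi/(2|v|)$. This is larger for the outer turn, to first order in the distance from $\Gamma$.
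\item To the left of $\psi_-$ the outer turn has an extra positive contribution.
\item To the right of $\psi_0$ the contribution is $\int(\kappa-C/N)\,|dy|$. The integrand is positive and increases with $\psi$. The outer arc has a larger range of $y$ and lies further right, so it contributes more.
\end{itemize}
Hence $I>I(\Gamma)$ outside $\Gamma$, and $dI/d\ell>0$ at $\Gamma$.

By Liouville's formula, the return map on the section satisfies $\log\Pi'(\ell)=I+O(\Pi(\ell)-\ell)$. If $I(\Gamma)=0$, this gives $\Pi''>0$ at $\Gamma$. Then $\Gamma$ would attract from inside, which is impossible for the innermost cycle around a sink. So $I(\Gamma)>0$. The next cycle outwards would have $I\le0$, so there is none.
\end{proof}

The next lemma provides the missing monotonicity in $\mu$.

\begin{lemma}\label{lem:loop}
Let $A\notin\cB$. If $A$ is not below $\cB$, there are no small circuits. If it is, a small loop exists for exactly one value $\mu_L$. This loop has positive trace and is unfolded transversally. Moreover $\mo<\mu_L<\mu_H$, and small cycles exist exactly for $\mu\in(\mu_L,\mu_H)$.
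\end{lemma}

\begin{proof}
\emph{Position of a loop.} Consider a small loop. By Lemma~\ref{lem:small} its trace is positive, and by Lemma~\ref{lem:est}(i) there is no inner circuit.

Suppose the saddle is the right endpoint of its range. Consider the region above the upper arc of the loop and, over $[\psi_s,\psi_-]$, above the nullcline. It is forward invariant, because $N<0$ on $(\psi_s,\psi_-]$. Orbits in it stay away from $s=0$ and $s=\infty$, so they accumulate on an inner circuit. This is a contradiction, and hence $\psi_-=\psi_s$.

Since $\cos\psi_s<a<0$, we may take $\psi_s\in(\pi/2,3\pi/2)$. We claim that
\begin{equation}\label{range}
\psi_+<3\pi-\psi_s .
\end{equation}
Otherwise the upper arc reaches $\psi=3\pi-\psi_s$, where $m=m(\psi_s)>2s_0$. It thus starts and ends this stretch above $s_0$. It cannot fall below $s_0$ before $\psi=3\pi/2$, and cannot climb back afterwards. So $s\ge s_0$ on the whole stretch, and $E$ strictly increases. But $E\le1/(2m)$, with equality at the saddle. This proves \eqref{range}.

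\emph{Transversality.} Put $\theta=(\psi-\psi_s)/2$, so that $\theta'=v$. In Appendix~\ref{app:ineq} we deduce from \eqref{range} that there is a constant $\lambda$ such that
\begin{equation}\label{key}
\theta C>\lambda N\qquad\text{at all regular points of the loop.}
\end{equation}
Let $\lambda_-<0<\lambda_+$ be the eigenvalues of the saddle. Then $Z\asymp e^{-(\lambda_++\lambda_-)\tau}$, so $Z\theta$ and $\zeta$ decay exponentially at both ends. By \eqref{id} and \eqref{key}, the Melnikov integral for $\mu$ is
\[
M=\int Z\theta'\,d\tau=-\int Z\,\theta C\,d\tau<-\lambda\int ZN\,d\tau=0 .
\]
The loop runs clockwise, so as $\mu$ increases the outgoing separatrix passes outside the incoming one. A loop with positive trace generates one cycle when it splits in this way, and none when it splits in the other way \cite{ALGM73}. By uniqueness of the small cycle, every small loop is therefore a left endpoint of the open set $\mathcal M$ of values of $\mu$ that have a small cycle.

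\emph{Continuation.} By Lemma~\ref{lem:small}, $\mathcal M$ is relatively compact in $(0,\infty)$. At an endpoint of one of its components, $P$ lies in the closed disc. Since $A\notin\cB$, the two equilibria are still distinct there. Take a Hausdorff limit of the cycles. It is not a cycle, by hyperbolicity. If it contains the antisaddle, the endpoint is $\mu_H$.

Otherwise the limit is a union of saddle loops, and it has a point with $v>0$ on the meridian of the antisaddle. Inner loops are excluded by Lemma~\ref{lem:est}(i), so it contains a small loop. It contains no other loop, since an outer one would need the same incoming separatrix.

It follows that every right endpoint equals $\mu_H$. Thus $\mathcal M$ is empty if there is no Hopf value. Otherwise $\mathcal M$ is nonempty, by the Hopf bifurcation, and equals an interval $(\mu_L,\mu_H)$ with a loop at $\mu_L$.

\emph{Order.} Consider the region below the lower arc of this loop and, over $[\psi_+,\psi_s+2\pi]$, below the nullcline. For $\mu>\mu_L$ the field points into it, and its closure has no equilibrium. Every outer circuit meets this region, hence stays in it and is not a loop. We saw that there is no outer loop at $\mu_L$ either. So $\mo<\mu_L$.
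\end{proof}

\paragraph{The curves $\cQ$ and $\cC$.} Put $d=\sqrt{R^2-1}=\tan\beta$, with $\beta\in(0,\pi/2)$. We now scale $s$ so that the double equilibrium is at $s=1$, $\psi=\varphi$. With $x=\psi-\varphi$, consider
\begin{equation}\label{sn}
u+iv=e^{-i\varphi}\big(id(s-1)+e^{-ix}-1\big).
\end{equation}
Here $\mu=d\sin\varphi$, $\omega=d\cos\varphi$ and $A=-Re^{i(\beta-\varphi)}$, with $|\varphi-\beta|<\pi/2$. For $\varphi<\pi/2$ this is the first saddle-node for $\gamma=\beta-\varphi$. For $\varphi>\pi/2$ it is the mirror image of the second saddle-node for $\gamma=\varphi-\beta$. The trace is $-d\sin\varphi-2\cos\varphi$. It is negative up to a value $\varphi_B>\pi/2$, which corresponds to $\cB$. By Lemma~\ref{lem:est}(iii) there are no loops for $\varphi\ge\varphi_B$.

There are three cases: a loop entering through the interior of the nodal sector, a loop entering along a strong separatrix, or no loop. The first case is open. So is the third, because by Lemmas~\ref{lem:est}(iii) and~\ref{lem:fam} it means that the loop at $\mi$ (respectively $\mo$) is a transversal saddle loop. The first case holds at $\varphi=\pi/2$, where $\omega=0$. The third holds for $\varphi\le0$ and at $\varphi_B$.

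In \eqref{sn} the parameter $\varphi$ rotates $(u,v)$, and \eqref{mel} gives
\[
M_\varphi=\int\frac Zs\,(u^2+v^2)\,d\tau>0 .
\]
On each of the intervals $(0,\pi/2)$ and $(\pi/2,\varphi_B)$, the nodal sector lies on a fixed side of the incoming strong separatrix. So all strong connections in one interval are crossed in the same direction. Hence each interval contains exactly one, at $\varphi_Q(d)$ and $\varphi_C(d)$ respectively. Both functions are analytic, and we put
\[
\gamma_Q=\beta-\varphi_Q,\qquad\gamma_C=\varphi_C-\beta .
\]
Then $-\gamma_Q<\gamma_C$. The inner loop is a saddle loop exactly when $\gamma>\gamma_Q$, and the outer one exactly when $\gamma>\gamma_C$.

We show that $\varphi_Q$ decreases. We have $(s-1)'=-s[\mu(s-1)+\cos\psi-\cos\varphi]$. So on the connection $s>1$ for $\varphi<\psi\le2\pi-\varphi$, and afterwards the level $1$ can only be crossed downwards. The strong eigenvector is $(\delta s,\delta\psi)=(\sin\varphi,-2\cos\varphi)$, so the connection arrives with $s>1$. Thus $s>1$ throughout, and
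\[
M_d=\int\frac Zs\,(s-1)(1-\cos x)\,d\tau>0 .
\]
Therefore $\varphi_Q$ decreases and $\gamma_Q$ increases. In particular, $\cQ$ meets each of the lines $b=0$ (where $\varphi=\beta$) and $a=-1$ (where $\varphi=2\beta$) exactly once.

To study large $d$, put $d=\nu^{-2}$ and $s=1+\nu y$. Let $\varphi=k\nu$ if $\nu>0$, and $\varphi=\pi+k\nu$ if $\nu<0$. In the time $\tau/|\nu|$, both cases give
\begin{align*}
\dot y&=-(1+\nu y)\Big(\frac{\sin k\nu}{\nu}\,y+\cos(x+k\nu)-\cos k\nu\Big),\\
\dot x&=2y\cos k\nu-2\nu\big(\sin(x+k\nu)-\sin k\nu\big).
\end{align*}
This system is analytic at $\nu=0$, where it is the pendulum with critical torque: $\dot x=2y$, $\dot y=1-\cos x-ky$. The centre separatrix of the pendulum overshoots the next saddle-node for small $k$, and enters its nodal sector for large $k$. So it forms a strong connection at some $k_0>0$; see \cite{Sch87}. This connection is transversal in $k$, because the Melnikov integrand is a positive multiple of $y^2$. It continues to an analytic function $k(\nu)$. By uniqueness, for small $\nu>0$,
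\[
\varphi_Q=\nu k(\nu),\qquad\varphi_C=\pi-\nu k(-\nu),\qquad\beta=\tfrac\pi2-\arctan\nu^2 .
\]
Thus $\varphi_Q+\varphi_C-2\beta$ and $\varphi_C-2\beta$ are analytic functions of $\nu\in[0,\infty)$. Both are positive for $d<1$, so both have finitely many zeros. This means that $\cQ\cap\cC$ and $\cC\cap\{a=-1\}$ are finite.

\paragraph{The curve $\cT$.} Return to $\omega=1$, and let $-1\le a<0$ and $b<-1$. Let $Y(A)=b+2|a|/\mo$ be the ordinate of $P$ at the outer loop, and put
\[
f_\pm=Y\mp\sqrt{1-a^2}.
\]
These functions are continuous. They have the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item $Y<b+2\sqrt{b^2-1}$, by Lemma~\ref{lem:est}(ii).
\item $f_->0$ on and below $\cB$. Indeed $\mo<\mu_2$ on $\cB$, and $\mo<\mu_H$ below it.
\item $Y>1$ for $b\le-100$. Otherwise $s_0\le0.6|b|$, and by \eqref{balance} the loop climbs through the band $0.6|b|\le s\le0.7|b|$. There $u\ge-1$ and $|v|\ge29$. So $\ell$ gains at most $2\pi/58<\log(7/6)$ in the band, a contradiction.
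\end{enumerate}
By (T2) and the local analysis, $\cT=\{f_+=0\}\cup\{f_-=0\}$.

To study this set, scale $s$ so that the zero-trace saddle is at $(s,\psi)=(1,\psi_s)$, with $\psi_s\in(\pi/2,3\pi/2)$. Then
\[
a=\cos\psi_s,\qquad\sigma:=\sin\psi_s,\qquad\mu=-2a,\qquad\omega=\sigma-b,\qquad u=\mu(s-1)+C .
\]
The zeros of $f_+$ have $\sigma\ge0$, and those of $f_-$ have $\sigma\le0$. By Lemma~\ref{lem:fam}(iii), near such a zero the splitting in this family equals $f_\pm$ times a factor of fixed sign. So a path along which \eqref{mel} has a fixed sign contains at most one zero of $f_\pm$, and that zero is simple.

\emph{The part $\sigma\ge0$.} Fix $a$ and vary $\omega$, so that $\delta u=0$ and $\delta v=s-1$. Along the loop $\psi$ decreases from $\psi_s$, and $C>0$ until $\psi=-\psi_s$. Hence $s<1$ up to that point. Afterwards the level $1$ can only be crossed upwards. The stable eigenvector satisfies $2\omega\,\delta s=(\lambda_--\mu)\,\delta\psi$, so the loop arrives with $s<1$. Thus $s<1$ throughout. Integrating the identity
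\[
\Big(\frac Zs(s-1)^2\Big)'=-\frac Zs\big(2u(s-1)+\mu(s-1)^3\big)
\]
gives
\[
M=\frac\mu2\int\frac Zs\,(s-1)^3\,d\tau<0 .
\]
By (T1) and (T3), $f_+$ therefore has exactly one zero for each $a\in[-1,0)$, and it satisfies $-100<b<-2/\sqrt3$. Call $A_0$ the zero with $a=-1$.

\emph{The part $\sigma\le0$.} Fix $R$, and use $\arg A$ and $\vartheta=\arg(-\varepsilon/A)$ as parameters. Increasing $\arg A$ at fixed $\vartheta$ multiplies $u+iv$ by a unit complex number, up to a shift of $\psi$. This gives $M=-\int Zs^{-1}(u^2+v^2)\,d\tau<0$. Decreasing $\vartheta$ at fixed $A$ gives a positive multiple of $\int Zv\,d\tau<0$.

Now increase $\psi_s$ in the zero-trace family. Since $da/d\psi_s=-\sigma\ge0$, the angle $\arg A$ does not decrease. Using $db/d\psi_s=a\sigma/b$, we find
\[
\operatorname{Im}(-\varepsilon\bar A)=-a(\sigma+b)<0,\qquad\frac{d|\varepsilon|^2}{d\psi_s}=-\frac{2a}{b}(\sigma+b)^2<0 .
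\]
The first inequality says that $\vartheta<0$. The saddle is the farther point where the ray meets the circle, so $|\varepsilon|=R\cos\vartheta+(1-R^2\sin^2\vartheta)^{1/2}$. The second inequality then gives $d\vartheta/d\psi_s<0$. Hence $M<0$.

So $f_-$ has at most one zero on the arc $\{|A|=R,\ -1\le a<0,\ b<-1\}$. By (T2) it is positive near $a=0$. At the other end of the arc it is negative if $R\le\sqrt2$, by (T1). If $R>\sqrt2$, that end lies on $a=-1$, where $f_-=f_+$. Therefore a zero exists exactly for $1<R\le|A_0|$.

Both descriptions apply at $A_0$, so the two parts join into one analytic arc. It is bounded, and it is closed in $\Omega$ by (T1). It meets $a=-1$ only at $A_0$. By (T2), only the part $\sigma>0$ can meet $\cB$, and it does so within the compact subarc $-100\le b\le-2/\sqrt3$ of $\cB$. By analyticity, $\cT\cap\cB$ is finite.

No Hopf value is at or below $\mo$. So the outer loop has positive trace exactly when $P$ is in the open disc, that is, when $f_+<0<f_-$. This set is nonempty and bounded, and it is open and closed in $\Omega\setminus\cT$. It is therefore the bounded component.

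\paragraph{Conclusion.} The set $\Sigma\cap\Omega$ consists of $\cB,\cQ,\cC,\cT$, their conjugates and two half-lines. Each of these is a properly embedded line in $\Omega$. We check that their pairwise intersections are finite.

The curves $\cB,\cC,\cT$ lie in $b<-1$, and $\bar\cQ$ lies in $b>-1$. The curves $\cQ$ and $\bar\cQ$ meet only where $\gamma_Q=0$. Since $\varphi_Q>0$, the part of $\cQ$ with $b\le0$ lies in $a<-1$, so it misses $\cB$ and $\cT$. The curve $\cC$ misses $\cB$ and $\cT$ by Lemmas~\ref{lem:est}(iii) and~\ref{lem:fam}(ii). The remaining pairs were treated above. So $\Sigma\cap\Omega$ becomes a finite graph in the one-point compactification of $\Omega$, and it has finitely many faces. This proves (a).

Let $A\notin\Sigma$. For $\omega>0$, the local analysis and Lemmas~\ref{lem:types}--\ref{lem:loop} account for every nonhyperbolic equilibrium, every nonhyperbolic cycle and every loop. They show that each is nondegenerate and transversal. The values that exist satisfy
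\[
0<\mi,\qquad\mu_1\le\mi<\mu_F<\mo\le\mu_2,\qquad\mo<\mu_L<\mu_H<\mu_2,
\]
and $\mi<\mo$ also when $\mu_F$ is absent. The equalities $\mi=\mu_1$ and $\mo=\mu_2$ are the events $\ev S^\circ$. They hold for $\gamma<\gamma_Q$ and $\gamma<\gamma_C$ respectively. This gives the sequence for $\alpha\in(0,\pi)$. The sequence for $\alpha\in(-\pi,0)$ is that of $\bar A$, read backwards. At $\alpha=0$ there is a bifurcation only if $|b|=1$, and it is $\ev S^\circ$. At $\alpha=\pi$ there is none. Putting these together for $b\le0$ gives (b). \qed

\subsection{Proof of Theorem~\ref{thm:vers}}

We use the following form of the theory of codimension-one bifurcations. It is due to Andronov and Leontovich and to Sotomayor \cite{ALGM73,Sot74}; see \cite{Tei77} for surfaces with boundary.

\begin{quote}
Let $X$ be a smooth vector field on a compact planar surface. Assume that the boundary carries no equilibria and only quadratic exterior tangencies. If all equilibria and cycles are hyperbolic and no orbit is a separatrix at both ends, then all nearby fields are topologically equivalent to $X$.

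Suppose instead that there is exactly one exception, of one of these kinds: a quadratic saddle-node with nonzero trace; a Hopf point with nonzero first Lyapunov number; a double cycle that is not approached by separatrices from both sides; a saddle loop with nonzero trace on which no separatrix accumulates. Then, in a $C^5$ neighbourhood of $X$, the fields with this degeneracy form a $C^1$ hypersurface. The topological type is constant on the hypersurface and on each of its two sides.
\end{quote}

\emph{Inner region.} Let $V$ be given by Lemma~\ref{lem:V} for $A(0)$. Take a large sublevel set $D_1$ of $V$, and consider on it the circle of fields \eqref{model} with $\varepsilon=e^{i\alpha}$. Near any given $\alpha$, remove a small symmetric disc around the origin, with boundary transverse to the flow, and pass to the quotient. The removed disc contains only a sink, a source or a nondegenerate Hopf bifurcation. For two fields in the same state, every equivariant homeomorphism of its boundary close to the identity extends to an equivalence inside.

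On the remaining annulus there is at most one saddle or saddle-node. So no separatrix accumulates on a loop, and separatrices lie on only one side of a cycle. By Theorem~\ref{thm:PD}(b), the statement quoted above applies at every $\alpha$, and the circle crosses the hypersurfaces transversally. The equivalences lift to equivariant ones.

Let $\alpha_1,\dots,\alpha_j$ be the bifurcation values. By compactness, every sufficiently close circle of equivariant fields on $D_1$ has exactly $j$ bifurcation values. They are close to the $\alpha_i$ and depend continuously on the perturbation. The portraits are equivalent at corresponding values and on corresponding intervals.

Put $r=|\varepsilon(\eta)|$, substitute $z=\sqrt r\,w$ in \eqref{general} and divide by $r$. We obtain
\[
\dot w=e^{i\alpha}w+A(\eta)w|w|^2+\bar w^3+O(r),\qquad\alpha=\arg\varepsilon(\eta),
\]
where the remainder is $O(r)$ with all its derivatives on $D_1$. Regard $\alpha$ as a free parameter. For small $\eta$ this circle of fields has bifurcation values $\alpha_i(\eta)$. Let $k_\eta$ be the piecewise linear homeomorphism of the circle that sends each $\alpha_i(\eta)$ to $\alpha_i$, and set
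\[
e(\eta)=r\exp\big(ik_\eta(\arg\varepsilon(\eta))\big),
\]
with $e=0$ when $r=0$. Then $e$ is continuous, and we have the required equivalence $h$ on $\sqrt r\,D_1$.

If $n=2$ and $\varepsilon$ is a local diffeomorphism, take $\eta=re^{i\alpha}$ and use the circles $r=\mathrm{const}$ instead. Then $k$ depends only on $r$, so $e$ is a homeomorphism.

\emph{Outer region.} Let $D$ be a small fixed sublevel set of $V$. Both fields differ from $X_0$ by $O(r|z|+|\eta||z|^3+|z|^5)$, with the corresponding bound on the derivatives. So Lemma~\ref{lem:V} applies to both on $D\setminus\sqrt r\,D_1$.

From a point of this annulus, follow the first field in the direction of decreasing $V$, until it reaches the inner boundary or a curve of minima. In the first case map the endpoint by $h$. In the second case map it to the point with the same value of $V$ on the corresponding curve of minima of the second field. The two rules agree at the tangency points of the inner boundary. Then follow the second field in the opposite time direction, back to the original value of $V$. This extends $h$ to an equivariant equivalence on $D$.

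If $r=0$, the same construction applies once the orbits tending to the origin are matched. For $|A|>1$ these are all the orbits, and we match them on $\partial D$. For $|A|<1$ they are eight separatrices, because the polar blow-up has only hyperbolic saddles, located where $\sin\psi=b$.

Finally, for two nearby values of $A$ in \eqref{model} the construction works on the whole plane. So the type of the family is locally constant on $\mathbb C\setminus\Sigma$. \qed

\appendix

\section{Splitting of a saddle-node connection}\label{app:sn}

A Melnikov formula for these loops is given in \cite{Sch87}. We include the argument because we need analytic dependence on the parameters.

Consider an analytic family with a quadratic saddle-node at the origin, with nonzero eigenvalue $-\lambda<0$. The strong stable manifold is analytic, also in the parameters. Straightening it, we get
\[
x'=x(cx+c_1y+O_2),\qquad y'=-\lambda y+O_2,\qquad c>0,
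\]
where $O_2$ denotes terms of order at least two. With $y=xY$ and $\kappa=\lambda/c$, the orbits in $x>0$ satisfy
\[
x^2\frac{dY}{dx}=-\kappa Y+h(x,Y),\qquad h=O(|x|+|Y|^2).
\]
The centre separatrix is the solution that tends to $0$ with $x$. It is the fixed point of
\[
Y(x)=\int_0^xe^{\kappa(1/x-1/t)}\,h(t,Y(t))\,\frac{dt}{t^2}.
\]
The kernel has $L^1$ norm $1/\operatorname{Re}\kappa$. So for small $x_0$ the right-hand side is a contraction on a small ball of bounded functions on $(0,x_0]$. This holds uniformly for complex parameters near the real ones. The fixed point is therefore holomorphic in the parameters.

Let $X$ be the field in the coordinates $(\psi,\ell)$, and let $\delta\Gamma$ be the variation of either separatrix. Since $(Z/s)'=-(Z/s)\operatorname{div}X$, we have
\[
\Big(\frac Zs\,X\wedge\delta\Gamma\Big)'=\frac Zs\,X\wedge\delta X=-2\,\frac Zs\,(v\,\delta u-u\,\delta v).
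\]
As $\tau\to-\infty$ we have $Z\to0$, and $X\wedge\delta\Gamma$ is bounded by Cauchy's estimate. As $\tau\to+\infty$ we have $Z=O(e^{\lambda\tau})$, and $X\wedge\delta\Gamma=O(e^{-2\lambda\tau})$ because the equilibrium does not move. Both boundary terms vanish, and \eqref{mel} follows.

\section{Proof of inequality \eqref{key}}\label{app:ineq}

Put $p=3\pi/2-\psi_s\in(0,\pi)$. By \eqref{range}, $0\le\theta<p$ on the loop. Let $x_0=\arcsin a<0$ and $\theta_0=(p+x_0)/2$. The saddle has positive trace, which means $\sin p>|a|$. Hence
\[
0<\theta_0<p/2,\qquad 0<p-\theta_0<\pi/2 .
\]
Let $\theta_f$ be the value of $\theta$ at the antisaddle. For some constant $n>0$,
\[
C=2\sin(\theta-\theta_0)\cos(\theta+\theta_0-p),\qquad N=n\sin\theta\,\sin(\theta-\theta_f).
\]
The cosine is positive on $[0,p]$, and $C>0$ at the antisaddle. So $\theta_0<\theta_f<p$.

Define
\[
\chi(\theta)=\frac{\theta\cos(\theta+\theta_0-p)}{\sin\theta}=\cos(p-\theta_0)\,\theta\cot\theta+\sin(p-\theta_0)\,\theta .
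\]
This function is positive and concave on $(0,p]$. Since $t/\sin t$ increases on $(0,\pi)$,
\[
\chi(\theta_0)\le\frac{\theta_0}{\sin\theta_0}=\frac{2\theta_0\cos\theta_0}{\sin2\theta_0}<\frac{p\cos\theta_0}{\sin p}=\chi(p).
\]
By concavity, $\chi(\theta)-\chi(\theta_0)$ has the sign of $\theta-\theta_0$. Therefore
\[
\theta C=2\chi(\theta)\sin\theta\,\sin(\theta-\theta_0)\ge2\chi(\theta_0)\sin\theta\,\sin(\theta-\theta_0).
\]
Finally, for $\theta,t\in[0,p]$ the quotient
\[
\frac{\sin(\theta-t)}{\cos(t-p/2)}=\cos(\theta-p/2)\big(\tan(\theta-p/2)-\tan(t-p/2)\big)
\]
is strictly decreasing in $t$. Comparing $t=\theta_0$ with $t=\theta_f$ gives \eqref{key}, with
\[
\lambda=\frac{2\chi(\theta_0)\cos(\theta_0-p/2)}{n\cos(\theta_f-p/2)} .
\]

\end{document}
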